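\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cb}{\mathcal C^\bullet}
\newcommand{\Hb}{H^\bullet}
\newcommand{\qH}{\mathrm qH^\bullet}
\newcommand{\RA}{\mathbb A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notn}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Formal Galois cochain algebras are right-angled}
\author{Claude}
\date{Autonomous unpublished manuscript}

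\begin{document}

\begin{abstract}
Let $p$ be a prime, and let $F$ be a field containing a primitive $p$-th root
of unity, and a primitive fourth root of unity if $p=2$. We prove that the
mod-$p$ Galois cochain algebra of $F$ is formal if and only if it is a homotopy
retract of the cochain algebra of a right-angled Artin pro-$p$ group on a
profinite graph. No finiteness assumption is made on $F$, and for odd $p$ the
same characterisation holds for every pro-$p$ group. Much of this rigidity
appears at a finite order which depends only on $p$. If the cochain algebra is
$A_{4p-2}$-formal, then the Galois cohomology of $F$ is a filtered colimit of
exterior face rings. It is therefore Koszul, and every nonzero class of degree
at least two is ramified at some valuation. We also show that
$A_{p+1}$-formality implies a strong approximation property for discrete
valuations. The proofs split the grading given by formality along the
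conjugacy classes of the group.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. For a profinite group $G$, we denote by $\Cb(G,\Fp)$ its
differential graded algebra of continuous cochains and by $\Hb(G,\Fp)$ its
cohomology. The algebra $\Cb(G,\Fp)$ is \emph{formal} if it is quasi-isomorphic
to $\Hb(G,\Fp)$. It is \emph{$A_n$-formal} if it has a minimal
$A_\infty$-model with $m_3=\dots=m_n=0$. Hopkins and Wickelgren \cite{HW} asked
whether the cochains of the absolute Galois group $G_F$ of a field $F$ are
formal.

The answer depends on the field. Real projective groups are formal by
P\'al--Quick \cite{PQreal}. Counterexamples were found by Positselski \cite{Po}
among local fields, by Harpaz--Wittenberg \cite[Example A.15]{GMT} for $\Q$ at
$p=2$, and by Merkurjev--Scavia \cite{MS} at all primes and over any base field
of characteristic different from $p$. In \cite{PQnf}, P\'al and Quick proved
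that a number field $K$ is never $A_3$-formal at an odd prime with
$\mu_p\not\subset K$. When $\mu_p\subset F$ and $F^\times/F^{\times p}$ is
finite, the problem is completely solved. The maximal pro-$p$ Galois group is
then of elementary type by the theorem of Pstr\k{a}gowski \cite{Pst}, and the
$A_n$-formality range of such groups is computed in \cite{PQalg}. However,
$F^\times/F^{\times p}$ is infinite for most fields, and in that case the
results above concern particular families of fields or groups. In this paper we
describe the formal Galois cochain algebras without any finiteness assumption.

\subsection{Main results}

Let $\Gamma$ be a finite graph. The right-angled Artin pro-$p$ group
$\RA(\Gamma)$ has one generator for each vertex, and its defining relations say
that adjacent generators commute. Its cohomology is the \emph{exterior face
ring} $E(\Gamma)$, the exterior algebra on generators $t_i$ indexed by the
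vertices, modulo $t_it_j=0$ for non-adjacent $i$ and $j$. Both constructions
extend to profinite graphs, and $\Cb(\RA(\Gamma),\Fp)$ is always formal, see
Section \ref{sec:retracts}. Our first result says that this is the only source
of formality in Galois cohomology. We consider fields satisfying
\begin{equation}\label{eq:roots}
\operatorname{char}F\ne p,\qquad \mu_p\subset F,\qquad
\text{and } \mu_4\subset F \text{ if } p=2. \tag{$*$}
\end{equation}

\begin{theorem}\label{thm:intro-retract}
Let $G=G_F$ for a field $F$ satisfying \eqref{eq:roots}, or let $p$ be odd and
let $G$ be any pro-$p$ group. Then the following are equivalent:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Cb(G,\Fp)$ is formal,
\item $\Cb(G,\Fp)$ is a homotopy retract of $\Cb(\RA(\Gamma),\Fp)$ for some
profinite graph $\Gamma$.
\end{enumerate}
\end{theorem}

This is proved in Theorem \ref{thm:retract}, where $\Gamma$ is given explicitly
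in terms of the cup product. Formality imposes infinitely many conditions. Our
main result shows that a bounded number of them, independent of the field,
already constrains the cohomology ring in almost the same way. We call a
cohomology class \emph{ramified} at a Krull valuation $v$ if it is not a sum of
symbols each of which either consists of $v$-units or has an entry in
$1+\mathfrak m_v$.

\begin{theorem}\label{thm:intro-main}
Let $F$ be a field satisfying \eqref{eq:roots}, and assume that $\Cb(G_F,\Fp)$
is $A_{4p-2}$-formal. Then the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\Hb(G_F,\Fp)$ is a filtered colimit of exterior face rings of finite
graphs. In particular, it is a Koszul algebra.
\item For $k\ge2$ and $0\ne\alpha\in H^k(G_F,\Fp)$, there is a nontrivial
valuation $v$ of $F$ such that $\alpha$ is ramified at $v$ and remains nonzero
over the henselisation $F_v^h$.
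\end{enumerate}
\end{theorem}

Thus $A_{4p-2}$-formality of a field implies the Koszulity conjecture of
Positselski and Vishik \cite{PV} for that field. It also implies a
local--global principle for the $p$-torsion of the Brauer group and for all
higher cohomology groups. The proof is given in Section \ref{sec:fields}. Our
third result concerns the independence of the valuations, see Theorem
\ref{thm:approx}.

\begin{theorem}\label{thm:intro-approx}
Let $F$ be a field containing a primitive $p$-th root of unity. Let $S$ be a
set of discrete valuations $F^\times\twoheadrightarrow\Z$ whose residue fields
are Hilbertian of characteristic different from $p$, and assume that every
element of $F^\times$ is a unit at almost all $v\in S$. If $\Cb(G_F,\Fp)$ is
$A_{p+1}$-formal, then the divisor map $F^\times\to\bigoplus_{v\in S}\Z/p$ is
surjective.
\end{theorem}

For instance, the degree of a divisor is an obstruction to formality for every
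function field of transcendence degree at least two over a field containing a
primitive $p$-th root of unity, see Corollary \ref{cor:function-fields}.

We point out three limits of these results. Theorem \ref{thm:intro-retract}
describes the cochain algebra, and we do not prove that the underlying pro-$p$
group is itself a right-angled Artin group. The assumption $\mu_4\subset F$ at
$p=2$ cannot be removed, since the real numbers are formal and have a class of
degree one with nonzero square. Finally, we do not determine the least order
for which Theorem \ref{thm:intro-main} holds. It lies between $2p$ and $4p-2$,
see Remark \ref{rem:sharp}.

\subsection{Outline of the proof of Theorem \ref{thm:intro-main}}

Put $V=H^1(G,\Fp)$. An $A_n$-formal cochain algebra gives a grading on a
truncation of the completed group algebra. The derivation attached to this
grading is a $1$-cocycle for the conjugation action of $G$. Pairing it with a
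class function $f$ therefore gives a character $\mu(f)\in V$. We think of $\mu$
as a $V$-valued measure. It satisfies $\mu(a)=a$ for $a\in V$, and each map
$D_f\colon a\mapsto\mu(fa)$ is a derivation for the cup product. Since the
coefficients have characteristic $p$, the indicator function of a fibre of
finitely many characters is a polynomial in these characters. Hence $\mu$ can
be applied to partitions of unity.

We use this to prove that any product of the derivations $D_f$ with
$\deg f\le p-1$ is again a derivation. This step involves at most four
characters at a time, which gives the order $4p-2$. Products of the $D_f$ then
write the identity as a sum of derivations having rank at most one on a given
finite-dimensional subspace $W\subset V$. These derivations are the vertices of
a graph $\Gamma$, and the cup-product relations of $W$ lift to $E(\Gamma)$. By
compactness, every nonzero class is detected by a family of pairwise commuting
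linear forms on $V$. For a field, such a family comes from a valuation.

\begin{remark}\label{rem:credit}
Our starting point is due to P\'al and Quick. Lemma \ref{lem:grading} is a dual
form of their cup-comparison \cite[Theorem 1.1]{PQalg}, and its proof uses the
twisting cochains of \cite[Section 3]{PQnf}; see also \cite{Po}. They obstruct
formality of surface groups by comparing dimensions of zeroth Hochschild
homology groups. We use first Hochschild cohomology instead, together with its
decomposition along conjugacy classes, for which compare Burghelea \cite{Bur}.
Proposition \ref{prop:pointwise} is a vanishing statement of the type of a
Bogomolov multiplier. A relation between that multiplier and modular group
algebras was found by Garc\'ia-Rodr\'iguez, Jaikin-Zapirain and Jezernik
\cite{GJJ}. The finitely generated right-angled Artin groups which are maximal
pro-$p$ Galois groups were determined by Snopce and Zalesskii \cite{SZ}. The
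passage from commuting forms to valuations rests on \cite{AEJ,Ef,Top}.
\end{remark}

\subsection{Content}

Section \ref{sec:measure} constructs the measure $\mu$. Section \ref{sec:face}
deduces the structure of the cohomology ring from $A_{4p-2}$-formality. Section
\ref{sec:retracts} proves Theorem \ref{thm:intro-retract}, and Section
\ref{sec:fields} proves Theorems \ref{thm:intro-main} and
\ref{thm:intro-approx}.

\section{Derivations and measures from \texorpdfstring{$A_n$}{An}-formality}
\label{sec:measure}

In this section, $G$ is a profinite group and $3\le n\le\infty$. We assume that
$\Cb=\Cb(G,\Fp)$ is $A_n$-formal, where $n=\infty$ means that it is formal. We
write $\Hb$ for its cohomology.

\begin{notn}\label{notn:basic}
We regard $V=H^1$ as a space of functions on $G$. Juxtaposition of functions
denotes their pointwise product, while
\[
(\varphi\cup\psi)(g,g')=\varphi(g)\psi(g'),\qquad
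\delta\varphi(g,g')=\varphi(g)+\varphi(g')-\varphi(gg').
\]
Let $R=\ker(V\otimes V\to H^2)$, and let $R_W=R\cap(W\otimes W)$ for a subspace
$W\subset V$. We put $K_0=\Fp$, $K_1=V$ and
$K_r=\bigcap_jV^{\otimes j}\otimes R\otimes V^{\otimes(r-2-j)}$. Deconcatenation
makes $\bigoplus_rK_r$ a graded coalgebra.

For $\rho=\sum_ia_i\otimes b_i\in W\otimes W$ and linear forms $z,w\in W^\vee$,
we set
\[
\rho(z,w)=\sum_iz(a_i)w(b_i),\qquad
\iota_z\rho=\sum_i\bigl(z(a_i)b_i-z(b_i)a_i\bigr)\in W.
\]
Elements of $G$ define linear forms by evaluation. If $\dim W=d<\infty$, then
$G\to W^\vee$ is surjective, and we write $\one_z$ for the indicator function
of the fibre over $z$. Thus $\sum_z\one_z=1$, and $\one_za=z(a)\one_z$ for
$a\in W$. Let $P_r$ be the span of the pointwise products of at most $r$
elements of $V$. If $a_1,\dots,a_d$ is a basis of $W$, then
\[
\one_z=\prod_{i=1}^d\bigl(1-(a_i-z(a_i))^{p-1}\bigr)\in P_{(p-1)d}.
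\]
\end{notn}

We extend functions on $G$ linearly to $\Fp[G]$. Let $N_r$ be the space of
continuous functions which vanish on the $(r+1)$-st power of the augmentation
ideal, and let $N_\infty=\bigcup_rN_r$. Each $N_r$ is stable under left and
right translation, so it is a coalgebra for $\Delta\varphi(x,y)=\varphi(xy)$. We
have $N_rN_s\subset N_{r+s}$, and hence $P_r\subset N_r$.

\begin{lemma}\label{lem:grading}
There is an isomorphism of coalgebras $b\colon\bigoplus_{r\le n}K_r\to N_n$
which is the natural inclusion on $K_0\oplus K_1$.
\end{lemma}

\begin{proof}
Let $(f_r)$ be an $A_\infty$-quasi-isomorphism to $\Cb$ from a minimal model
with $m_r=0$ for $3\le r\le n$, inducing the identity on cohomology. For
$r\le n$, restrict its $r$-th defining identity to $K_r$. The terms containing
$m_2$ vanish by the definition of $K_r$, and the terms containing higher
operations vanish by assumption. After the sign normalisation of
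\cite[Section 3]{PQnf}, the maps $b_r=\pm f_r|_{K_r}$ satisfy
$\delta b_r=-\sum_{0<i<r}b_i\cup b_{r-i}$. With $b_0=1$, this says that
$b=\bigoplus b_r$ is a map of coalgebras. For $k\in K_r$, it follows that
\[
b(k)\bigl((g_1-1)\cdots(g_s-1)\bigr)=
\begin{cases}k(g_1,\dots,g_r)&\text{if } s=r,\\ 0&\text{if } s>r.\end{cases}
\]
Hence $b$ is injective and $b(K_r)\subset N_r$.

Conversely, let $\varphi\in N_r$ with $1\le r\le n$. The function
$\sigma(g_1,\dots,g_r)=\varphi((g_1-1)\cdots(g_r-1))$ is continuous and additive
in each variable, so $\sigma\in V^{\otimes r}$. Fix all variables except $g_j$
and $g_{j+1}$. The resulting function of two variables is $-\delta\psi$, where
\[
\psi(g)=\varphi\bigl((g_1-1)\cdots(g_{j-1}-1)(g-1)(g_{j+2}-1)\cdots(g_r-1)\bigr).
\]
It therefore lies in $R$, which shows $\sigma\in K_r$. Now
$\varphi-b(\sigma)\in N_{r-1}$, and surjectivity follows by induction on $r$.
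\end{proof}

The dual $\Lambda=N_n^\vee=\prod_{r\le n}K_r^\vee$ is thus a complete graded
algebra, and evaluation is a homomorphism $G\to\Lambda^\times$. Let
$\theta\colon\Lambda\to\Lambda[\eps]/(\eps^3)$ be the algebra homomorphism which
multiplies the component of degree $r$ by $(1+\eps)^r$. We write
\[
u(g)=\theta(g)g^{-1}=1+\eps\,c(g)+\eps^2c_2(g).
\]
From $u(gg')=u(g)\cdot gu(g')g^{-1}$ we obtain
\begin{align}
c(gg')&=c(g)+gc(g')g^{-1},\label{eq:c1}\\
c_2(gg')&=c_2(g)+gc_2(g')g^{-1}+c(g)\cdot gc(g')g^{-1}.\label{eq:c2}
\end{align}
For $\varphi\in N_n$, the functions $\pair\varphi c$ and $\pair\varphi{c_2}$ on
$G$ are continuous, since $\Delta\varphi$ is a finite sum of tensors. We have
$\pair1{u(g)}=1$, and $\pair a{u(g)}=(1+\eps)a(g)-a(g)$ for $a\in V$. Hence
\begin{equation}\label{eq:moments}
\pair1c=0,\qquad \pair ac=a,\qquad \pair a{c_2}=0.
\end{equation}

\begin{definition}
For $f\in P_n$, we put $\mu(f)=\pair fc$. Since $f$ is invariant under
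conjugation, \eqref{eq:c1} shows that $\mu(f)\in V$. For $f\in P_{n-2}$, we
define $D_f\colon V\to V$ by $D_f(a)=\mu(fa)$. By \eqref{eq:moments},
$D_1=\id$.

A linear map $D\colon V\to V$ is a \emph{derivation} if
$\widehat D=D\otimes1+1\otimes D$ preserves $R$. In other words,
$\sum a_i\cup b_i=0$ in $H^2$ implies $\sum(Da_i\cup b_i+a_i\cup Db_i)=0$.
\end{definition}

\begin{proposition}\label{prop:derivation}
For every $f\in P_{n-2}$, the map $D_f$ is a derivation.
\end{proposition}

\begin{proof}
Let $\rho=\sum a_i\otimes b_i\in R$. There is a continuous function $h$ with
\begin{equation}\label{eq:h}
h(xy)=h(x)+h(y)+\rho(x,y).
\end{equation}
Then $h\in N_2$, so $fh\in N_n$. Applying \eqref{eq:h} to both sides of
$gy=(gyg^{-1})g$ gives
\begin{equation}\label{eq:hconj}
h(gyg^{-1})=h(y)+\rho(g,y)-\rho(y,g).
\end{equation}
Thus conjugation by $g$ sends $fh$ to
$fh+\sum(a_i(g)fb_i-b_i(g)fa_i)$. Pairing \eqref{eq:c1} with $fh$ now yields
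\begin{equation}\label{eq:first-order}
-\delta\pair{fh}c=\sum_i\bigl(a_i\cup D_fb_i-b_i\cup D_fa_i\bigr).
\end{equation}
The assertion follows from graded commutativity of $\Hb$.
\end{proof}

Next we show that a tensor is a relation as soon as it looks like one at every
point of $W^\vee$. For odd $p$ this follows quickly from Proposition
\ref{prop:derivation}. At $p=2$ we also need the second-order term $c_2$.

\begin{proposition}\label{prop:pointwise}
Assume that $a\cup a=0$ in $H^2$ for all $a\in V$. Let $W\subset V$ be a
subspace of finite dimension $d$ with $(p-1)d+2\le n$. If $\nu\in W\otimes W$
satisfies $\iota_s\nu\in\iota_s(R_W)$ for every $s\in W^\vee$, then $\nu\in R$.
\end{proposition}

\begin{proof}
The image of $\iota_s$ lies in $\ker(s)\subset W$. It suffices to construct, for
$s\ne0$, linear maps $T_s\colon\ker(s)\to H^2$ such that
\begin{enumerate}[label=\textnormal{(\alph*)}]
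\item the class in $H^2$ of any $\nu\in W\otimes W$ is
$\sum_{s\ne0}T_s(\iota_s\nu)$,
\item $T_s(\iota_s\rho)=0$ for all $\rho\in R_W$.
\end{enumerate}
All $\one_z$ lie in $P_{n-2}$. Put $\chi_z=\mu(\one_z)$. By \eqref{eq:moments},
\begin{equation}\label{eq:chi}
\sum_z\chi_z=0\qquad\text{and}\qquad\sum_zz(a)\chi_z=a\quad\text{for }a\in W.
\end{equation}

For odd $p$, we take $T_s(e)=\frac12\chi_s\cup e$. Then (a) follows from
\eqref{eq:chi}, and (b) is Proposition \ref{prop:derivation} for $f=\one_s$.

Now let $p=2$, and put $k_s=\pair{\one_s}{c_2}$. Sums over $z+w=s$ run over
ordered pairs in $W^\vee$, and sums over $\{z,w\}$ run over the unordered pairs
with $z+w=s$. By \eqref{eq:c2}, $\delta k_s=\sum_{z+w=s}\chi_z\cup\chi_w$. Since
\begin{equation}\label{eq:sym}
\delta(\chi_z\chi_w)=\chi_z\cup\chi_w+\chi_w\cup\chi_z,
\end{equation}
the function $k_s'=k_s+\sum_{\{z,w\}}\chi_z\chi_w$ lies in $V$ for $s\ne0$. For
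$e\in\ker(s)$ we have $z(e)=w(e)$, so we may define
\[
T_s(e)=e\cup k_s'+\sum_{\{z,w\}}z(e)\,\chi_z\cup\chi_w\in H^2.
\]
For $\nu\in W\otimes W$ and any $s\in W^\vee$, consider the $2$-cochain
\[
\Theta_s(\nu)=\iota_s\nu\cup k_s+
\sum_{z+w=s}\Bigl(\nu(z,w)\,\chi_z\cup\chi_w+\iota_z\nu\cup(\chi_z\chi_w)\Bigr).
\]
If $z+w=s$, then $\iota_z\nu+\iota_w\nu=\iota_s\nu$ and
$\nu(z,w)+\nu(w,z)=z(\iota_s\nu)$. Together with \eqref{eq:sym}, this shows that
$\Theta_s(\nu)$ is a cocycle representing $T_s(\iota_s\nu)$ when $s\ne0$.
Moreover,
\[
\Theta_0(\nu)=\sum_z\nu(z,z)\,\chi_z\cup\chi_z+\sum_z\iota_z\nu\cup\chi_z
\]
is a coboundary. Indeed, the first sum is one by assumption, and for
$\nu=a\otimes b$ the second sum is $a\cup b+b\cup a$ by \eqref{eq:chi}.

We now add up the $\Theta_s(\nu)$ over all $s$. The first terms contribute
zero, because $\sum_ss(a)k_s=\pair a{c_2}=0$ for $a\in W$. By \eqref{eq:chi},
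the second terms contribute the cocycle $\nu$ and the third terms contribute
zero. This proves (a).

For (b), let $\rho\in R_W$ and choose $h$ as in \eqref{eq:h}. Put
$e_z=\iota_z\rho$ and $H_z=\pair{\one_zh}c$. By \eqref{eq:first-order},
$\delta H_z=e_z\cup\chi_z$. Expanding $(H_z\chi_w)(gg')$ therefore gives
\begin{equation}\label{eq:Hchi}
\delta(H_z\chi_w)=H_z\cup\chi_w+\chi_w\cup H_z+(e_z\chi_w)\cup\chi_z
+e_z\cup(\chi_z\chi_w).
\end{equation}
By \eqref{eq:h} and \eqref{eq:hconj}, we have
\[
(\one_sh)(x\cdot gyg^{-1})=
\sum_{z+w=s}\one_z(x)\one_w(y)\bigl(h(x)+h(y)+\rho(z,w)+e_w(g)\bigr).
\]
Pairing \eqref{eq:c2} with $\one_sh$ thus gives
\begin{multline*}
\delta\pair{\one_sh}{c_2}=e_s\cup k_s\\
+\sum_{z+w=s}\Bigl(H_z\cup\chi_w+\chi_z\cup H_w+\rho(z,w)\,\chi_z\cup\chi_w
+(e_w\chi_z)\cup\chi_w\Bigr).
\end{multline*}
We add \eqref{eq:Hchi} for all ordered pairs with $z+w=s$, and interchange $z$
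and $w$ in its second and third terms. All terms involving $H$, and the terms
$(e_w\chi_z)\cup\chi_w$, cancel. What remains is
\[
\Theta_s(\rho)=\delta\Bigl(\pair{\one_sh}{c_2}+\sum_{z+w=s}H_z\chi_w\Bigr),
\]
which proves (b).
\end{proof}

\section{Exterior face rings and \texorpdfstring{$A_{4p-2}$}{A(4p-2)}-formality}
\label{sec:face}

From now on, cup products are taken in cohomology. We write $\qH=T(V)/(R)$ for
the quadratic algebra defined by the cup product.

\begin{definition}
A profinite group $G$ has \emph{decomposable relations} if $a\cup a=0$ for all
$a\in V$ and $R$ is spanned by pure tensors.
\end{definition}

\begin{lemma}\label{lem:decomposable}
The group $G$ has decomposable relations in each of the following cases:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $G=G_F$ for a field $F$ satisfying \eqref{eq:roots},
\item $p$ is odd and $\Cb(G,\Fp)$ is formal.
\end{enumerate}
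In case \textnormal{(i)}, we also have $\qH=\Hb$.
\end{lemma}

\begin{proof}
In case (i), the norm residue theorem of Merkurjev--Suslin, Rost and Voevodsky
\cite{Voe} identifies $\Hb$ with the tensor algebra on
$V=F^\times/F^{\times p}$ modulo the ideal generated by the tensors
$x\otimes(1-x)$. We have $a\cup a=a\cup(-1)=0$, since $-1$ is a $p$-th power.

In case (ii), squares vanish because $p$ is odd. Let $\rho\in R_W$ with
$\dim W<\infty$. Then $2\rho=\sum_s\widehat D_{\one_s}\rho$, and each summand
lies in $R$ by Proposition \ref{prop:derivation}. The summand for $s$ differs
from the pure tensor $\mu(\one_s)\otimes\iota_s\rho$ by a symmetric tensor.
Symmetric tensors are spanned by the relations $a\otimes a$, so the assertion
follows.
\end{proof}

For the rest of this section, we assume that $G$ has decomposable relations and
that $\Cb(G,\Fp)$ is $A_n$-formal with $4p-2\le n\le\infty$.

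\begin{lemma}\label{lem:key}
Let $a,b,b'\in V$ satisfy $a\cup b=a\cup b'=0$. If $b\cup b'\in a\cup V$, then
$b\cup b'=0$.
\end{lemma}

\begin{proof}
Write $b\cup b'=a\cup a'$, and let $W$ be the span of $a,a',b,b'$. By
Proposition \ref{prop:pointwise}, it suffices to show that
$\iota_s(b\otimes b')\in\iota_s(R_W)$ for every $s\in W^\vee$. If $s(a)\ne0$,
this follows from the identity
\[
s(a)\,\iota_s(b\otimes b')=s(b)\,\iota_s(a\otimes b')-s(b')\,\iota_s(a\otimes b).
\]
If $s(b)=s(b')=0$, then $\iota_s(b\otimes b')=0$. In the remaining case,
$s(a)=0$ and one of $\iota_s(a\otimes b)$ and $\iota_s(a\otimes b')$ is a
nonzero multiple of $a$. Then $\iota_s(R_W)$ contains
$\iota_s(a\otimes a')=-s(a')a$. It also contains
$\iota_s(b\otimes b'-a\otimes a')$, and hence $\iota_s(b\otimes b')$.
\end{proof}

A product of two derivations is usually not a derivation. The next result is
the main consequence of formality that we use.

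\begin{proposition}\label{prop:product}
Let $D$ be a derivation. Let $q\in P_{p-1}$, or let $q\in P_\infty$ if
$n=\infty$. Then $D_qD$ is a derivation.
\end{proposition}

\begin{proof}
For linear maps $X,Y\colon V\to V$, we have
\begin{equation}\label{eq:cross}
\widehat X\,\widehat Y=\widehat{XY}+(X\otimes Y+Y\otimes X).
\end{equation}
Since $R$ is spanned by pure tensors, it suffices to show that $a\cup b=0$
implies $Da\cup D_qb+D_qa\cup Db=0$. Let $W$ be the span of $a$ and $b$. Then
$W\cup W=0$. As $D_qe=\sum_{w\in W^\vee}w(e)\mu(q\one_w)$ for $e\in W$, we have
\[
Da\cup D_qb+D_qa\cup Db
=\sum_{w\ne0}\mu(q\one_w)\cup D\bigl(\iota_w(a\otimes b)\bigr).
\]
We show that each summand vanishes. Fix $w\ne0$, and put
\[
f=q\one_w,\qquad e=\iota_w(a\otimes b),\qquad x=De,\qquad y=\mu(f).
\]
Choose $e'\in W$ with $w(e')=1$. Since $w(e)=0$, we have $fe=0$ and $fe'=f$ as
functions on $G$.

Let $\psi\in P_1$. If $q\in P_{p-1}$, then $f\psi\in P_{3p-2}\subset P_{n-2}$.
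So in either case $D_{f\psi}$ is a derivation. It sends $e$ to $0$ and $e'$ to
$\mu(f\psi)$. Applying it to $e\cup e'=0$ gives
\begin{equation}\label{eq:annihilate}
e\cup\mu(f\psi)=0\qquad\text{for all }\psi\in P_1.
\end{equation}
In particular $e\cup y=0$. Applying $D$ to this relation gives
$x\cup y=-e\cup Dy$.

On the other hand, applying $D$ to $e\cup e'=0$ gives
$x\cup e'+e\cup De'=0$. Applying $D_f$ to this relation gives
\[
\mu(fx)\cup e'+x\cup y+e\cup\mu(f\,De')=0.
\]
The last term vanishes by \eqref{eq:annihilate}. Hence
\[
e'\cup\mu(fx)=x\cup y\in e\cup V.
\]
Since $e\cup e'=0$ and $e\cup\mu(fx)=0$, Lemma \ref{lem:key} shows that
$x\cup y=0$.
\end{proof}

\begin{notn}
Let $\mathfrak a\subset\operatorname{End}(V)$ be the associative algebra
generated by the maps $D_q$ with $q$ as in Proposition \ref{prop:product}. By
induction on the length of a word in the $D_q$, every element of $\mathfrak a$
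is a derivation. For $W\subset V$, we say that two linear forms $z$ and $z'$
\emph{commute on $W$} if $\rho(z,z')=\rho(z',z)$ for all $\rho\in R_W$. For
$W=V$, we simply say that they \emph{commute}.
\end{notn}

\begin{lemma}\label{lem:orthogonal}
Let $X,X'\in\mathfrak a$. Assume that $Xa=z(a)\chi$ and $X'a=z'(a)\chi'$ for all
$a\in W$, where $z,z'\in W^\vee$ and $\chi,\chi'\in V$. If
$\chi\cup\chi'\ne0$, then $z$ and $z'$ commute on $W$.
\end{lemma}

\begin{proof}
The maps $X$, $X'$ and $XX'$ are derivations. By \eqref{eq:cross},
$X\otimes X'+X'\otimes X$ preserves $R$. It sends $\rho\in R_W$ to a tensor
whose class in $H^2$ is $(\rho(z,z')-\rho(z',z))\,\chi\cup\chi'$.
\end{proof}

\begin{lemma}\label{lem:partition}
For every finite-dimensional $W\subset V$, there are
$X_1,\dots,X_m\in\mathfrak a$ with $\sum_iX_i=\id$ and $\dim X_i(W)\le1$ for
all $i$.
\end{lemma}

\begin{proof}
For $e\in V$, put $Q_e=D_{1-e^{p-1}}\in\mathfrak a$. Then
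$Q_e(e)=\mu(e-e^p)=0$. Let $a,b\in V$ be linearly independent, and let $e$ run
through generators of the $p+1$ lines in their span. At any element of $G$,
either exactly one or all $p+1$ of these characters vanish. Hence
$\sum_e(1-e^{p-1})=1$, and so $\sum_eQ_e=\id$.

Let $X\in\mathfrak a$ with $\dim X(W)\ge2$, and choose $a,b\in X(W)$. Then
$X=\sum_eQ_eX$ and $\dim Q_eX(W)<\dim X(W)$ for each $e$. Starting from
$X=\id$, we obtain the assertion after finitely many steps.
\end{proof}

\begin{theorem}\label{thm:face}
Let $G$ be a profinite group with decomposable relations such that
$\Cb(G,\Fp)$ is $A_{4p-2}$-formal.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The algebra $\qH$ is a filtered colimit of exterior face rings of finite
graphs, and it is Koszul.
\item For every nonzero $\alpha\in\mathrm qH^k$, there are pairwise commuting
$z_1,\dots,z_k\in V^\vee$ such that the linear form
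\[
\mathrm qH^k\to\Fp,\qquad a_1\cup\dots\cup a_k\mapsto\det\bigl(z_i(a_j)\bigr)
\]
does not vanish on $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $\qH$ is the filtered colimit of the algebras $B_W=T(W)/(R_W)$ for
finite-dimensional $W\subset V$. Fix $W$, choose $X_1,\dots,X_m$ as in Lemma
\ref{lem:partition}, and write $X_ia=w_i(a)\chi_i$ for $a\in W$. Let $\Gamma$ be
the graph on $\{1,\dots,m\}$ in which $i$ and $j$ are adjacent when
$\chi_i\cup\chi_j\ne0$. Then $t_i\mapsto\chi_i$ defines a homomorphism
$E(\Gamma)\to\qH$. The map $a\mapsto\sum_iw_i(a)t_i$ sends $\rho\in R_W$ to
\[
\sum_{i<j}\bigl(\rho(w_i,w_j)-\rho(w_j,w_i)\bigr)t_it_j.
\]
This is zero in $E(\Gamma)$, since adjacent vertices give forms which commute on
$W$ by Lemma \ref{lem:orthogonal}. As $\sum X_i=\id$, we have factored the
natural map as
\begin{equation}\label{eq:factor}
B_W\longrightarrow E(\Gamma)\longrightarrow\qH.
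\end{equation}

Every homomorphism from a finitely presented connected graded algebra to $\qH$
factors through some $B_W$, and hence through an exterior face ring. The face
rings are therefore cofinal in the filtered category of such algebras over
$\qH$, and their colimit is $\qH$. Exterior face rings of finite graphs are
Koszul by Fr\"oberg \cite{Fr}, and $\operatorname{Tor}$ commutes with filtered
colimits of algebras. This proves (i).

For (ii), the displayed linear form is well defined by Laplace expansion, since
the $z_i$ commute. Lift $\alpha$ to $\widetilde\alpha\in\bigwedge^kW_0$ with
$\dim W_0<\infty$. For a finite-dimensional $W\supset W_0$, let
$Z_W\subset(V^\vee)^k$ be the closed set of tuples which commute pairwise on
$W$ and on which $\widetilde\alpha$ is nonzero. The image of $\widetilde\alpha$
in the ring $E(\Gamma)$ of \eqref{eq:factor} is nonzero. So it has a nonzero
coefficient at a monomial $t_{i_1}\cdots t_{i_k}$ with pairwise adjacent
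indices. This coefficient is $\widetilde\alpha(w_{i_1},\dots,w_{i_k})$.
Extending these forms to $V$ gives a point of $Z_W$. The sets $Z_W$ decrease as
$W$ grows and $(V^\vee)^k$ is compact, so they have a common point.
\end{proof}

\section{Formal cochain algebras as retracts}\label{sec:retracts}

\begin{definition}
A \emph{profinite graph} $\Gamma$ is a profinite set with a closed, reflexive
and symmetric adjacency relation. A finite partition into clopen subsets
defines a finite graph $\Gamma'$, in which two distinct parts are adjacent if
they contain adjacent points. We set
\[
\RA(\Gamma)=\varprojlim\RA(\Gamma'),\qquad E(\Gamma)=\varinjlim E(\Gamma').
\]
Here the transition maps of the groups send vertices to vertices, and those of
the rings send the generator $t_Z$ of a part $Z$ to the sum of the generators of
the finer parts contained in $Z$.
\end{definition}

\begin{definition}
A differential graded algebra $\mathcal C$ is a \emph{homotopy retract} of
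$\mathcal C'$ if there are $A_\infty$-morphisms
$\mathcal C\to\mathcal C'\to\mathcal C$ whose composite is a quasi-isomorphism.
\end{definition}

The following fact is well known for finite graphs.

\begin{lemma}\label{lem:raag-formal}
For every profinite graph $\Gamma$, the algebra $\Cb(\RA(\Gamma),\Fp)$ is
quasi-isomorphic to $E(\Gamma)$ with zero differential.
\end{lemma}

\begin{proof}
First let $\Gamma$ be finite. Let $U$ be the graded algebra with generators
$x_i$ of degree one and relations $x_ix_j=x_jx_i$ for adjacent $i$ and $j$.
Sending the $i$-th group generator to $1+x_i$ identifies
$\Fp[\![\RA(\Gamma)]\!]$ with the completion of $U$. The normalised cochain
algebra is then the cobar construction on $\bigoplus_{r\ge1}U_r^\vee$. The
algebra $U$ is the quadratic dual of $E(\Gamma)$ and is Koszul \cite{Fr}. Hence
the projection onto $U_1^\vee$ induces a quasi-isomorphism of differential
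graded algebras from the normalised cochains to $E(\Gamma)$. This construction
is compatible with the transition maps, since they send vertices to vertices.
The general case follows by passing to the colimit.
\end{proof}

For a profinite group $G$, let $\Gamma_G$ be the profinite graph with vertex set
$V^\vee$ in which two linear forms are adjacent if they commute.

\begin{proposition}\label{prop:ring-retract}
Let $G$ be a profinite group with decomposable relations such that
$\Cb(G,\Fp)$ is formal. Then $\qH$ is a retract of the graded algebra
$E(\Gamma_G)$.
\end{proposition}

\begin{proof}
For a finite-dimensional $W\subset V$, let $\Gamma_W$ be the quotient graph of
$\Gamma_G$ on $W^\vee$. These quotients are cofinal. Adjacent vertices of
$\Gamma_W$ commute on $W$. As in the proof of Theorem \ref{thm:face}, it follows
that $a\mapsto\sum_zz(a)t_z$ defines a homomorphism $B_W\to E(\Gamma_W)$. These
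maps are compatible and give $\qH\to E(\Gamma_G)$.

In the other direction, we send $t_z$ to $\mu(\one_z)$. This is defined for all
$W$ because $n=\infty$, and it is compatible with refinement because $\mu$ is
linear. We have to show that $\mu(\one_z)\cup\mu(\one_{z'})=0$ when $z$ and $z'$
are distinct and non-adjacent in $\Gamma_W$. By compactness, there is a
finite-dimensional $W'\supset W$ such that no extension $w$ of $z$ to $W'$
commutes on $W'$ with an extension $w'$ of $z'$. Lemma \ref{lem:orthogonal},
applied to $D_{\one_w}$ and $D_{\one_{w'}}$, gives
$\mu(\one_w)\cup\mu(\one_{w'})=0$. Summing over $w$ and $w'$ proves the claim.

We thus obtain a homomorphism $E(\Gamma_G)\to\qH$. The composite sends $a\in W$
to $\sum_zz(a)\mu(\one_z)=\mu(a)=a$, so it is the identity of $\qH$.
\end{proof}

\begin{theorem}\label{thm:retract}
Let $G=G_F$ for a field $F$ satisfying \eqref{eq:roots}, or let $p$ be odd and
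let $G$ be a pro-$p$ group. Then the following are equivalent:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\Cb(G,\Fp)$ is formal,
\item $\Cb(G,\Fp)$ is a homotopy retract of $\Cb(\RA(\Gamma_G),\Fp)$,
\item $\Cb(G,\Fp)$ is a homotopy retract of $\Cb(\RA(\Gamma),\Fp)$ for some
profinite graph $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (a). The group $G$ has decomposable relations by Lemma
\ref{lem:decomposable}. We also have $\qH=\Hb$. For fields this is part of the
same lemma. For pro-$p$ groups it follows from Positselski's theorem \cite{Po}
that a pro-$p$ group with formal cochains has Koszul, and hence quadratic,
cohomology. By Proposition \ref{prop:ring-retract}, $\Hb$ is a retract of
$E(\Gamma_G)$. These two algebras are quasi-isomorphic to the two cochain
algebras, by (a) and Lemma \ref{lem:raag-formal}. This proves (b), and (b)
implies (c).

Assume (c). Consider the composite
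\[
\Hb\longrightarrow E(\Gamma)\longrightarrow\Cb(\RA(\Gamma),\Fp)
\longrightarrow\Cb(G,\Fp),
\]
where the first arrow is induced on cohomology by the first map of the
retraction, the second is an $A_\infty$-quasi-isomorphism given by Lemma
\ref{lem:raag-formal}, and the third is the second map of the retraction. It is
an $A_\infty$-quasi-isomorphism whose source has no higher operations. This
proves (a).
\end{proof}

\begin{remark}
For odd $p$, Lemma \ref{lem:decomposable} and Proposition
\ref{prop:ring-retract} apply to every profinite group with formal cochains.
In particular, $\qH$ is a retract of $E(\Gamma_{G_F})$ for every field $F$ whose
mod-$p$ Galois cochains are formal, whether or not $\mu_p\subset F$.
\end{remark}

\section{Ramification and approximation for fields}\label{sec:fields}

Let $F$ be a field with a chosen primitive $p$-th root of unity. We identify $V$
with $F^\times/F^{\times p}$, so that elements of $V^\vee$ are homomorphisms
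$F^\times\to\Fp$. If $z,z'\in V^\vee$ commute, then the Steinberg relation gives
\begin{equation}\label{eq:Cpair}
z(x)z'(1-x)=z(1-x)z'(x)\qquad\text{for all }x\in F\setminus\{0,1\}.
\end{equation}
We use the following theorem on such pairs, see \cite[Section 3]{Top}. It goes
back to the theory of rigid elements \cite{AEJ,Ef}.

\begin{theorem}\label{thm:Cpair}
Let $z,z'\colon F^\times/\{\pm1\}\to\Fp$ be linearly independent homomorphisms
satisfying \eqref{eq:Cpair}. Then some nonzero linear combination of $z$ and
$z'$ vanishes on the unit group of a valuation ring of $F$.
\end{theorem}

The next consequence is standard. We include the short proof.

\begin{lemma}\label{lem:valuation}
Let $F$ satisfy \eqref{eq:roots}, and let $z_1,\dots,z_k\in V^\vee$ be linearly
independent and pairwise commuting, with $k\ge2$. Then there is a nontrivial
valuation $v$ such that all $z_j$ vanish on $1+\mathfrak m_v$ and some nonzero
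linear combination $\lambda$ of the $z_j$ vanishes on the $v$-units.
\end{lemma}

\begin{proof}
Theorem \ref{thm:Cpair} provides $\lambda$ and a valuation $v$ such that
$\lambda$ factors through the value group. We coarsen $v$ by the largest convex
subgroup on which $\lambda$ vanishes. Then $\lambda$ vanishes on no nonzero
convex subgroup, and $v$ is nontrivial because $\lambda\ne0$.

Let $0\ne t\in\mathfrak m_v$. If $\lambda(t)\ne0$, then \eqref{eq:Cpair} and
$\lambda(1-t)=0$ give $z_j(1-t)=0$. Suppose that $\lambda(t)=0$. The interval
$[0,v(t)]$ generates a nonzero convex subgroup. So there is an element $t'$ with
$0<v(t')<v(t)$ and $\lambda(t')\ne0$. Write $(1-t)(1-t')=1-t''$. Then
$v(t'')=v(t')$, and the first case applies to both $t'$ and $t''$. Hence
$z_j(1-t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-main}]
By Lemma \ref{lem:decomposable}, Theorem \ref{thm:face} applies to $G_F$ and
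$\qH=\Hb$. This proves (i).

For (ii), choose $z_1,\dots,z_k$ as in Theorem \ref{thm:face}(ii), and let
$\Phi\colon H^k\to\Fp$ be the corresponding determinant. Since
$\Phi(\alpha)\ne0$, the $z_j$ are linearly independent. Let $v$ and $\lambda$ be
as in Lemma \ref{lem:valuation}. A symbol with an entry in $1+\mathfrak m_v$
gives a matrix with a zero column. A symbol of $v$-units gives a matrix whose
rows satisfy the linear relation $\lambda$. So $\Phi$ vanishes on both kinds of
symbols, and $\alpha$ is ramified at $v$.

Let $L=F^h_v$, with maximal ideal $\mathfrak m_L$. Since $L/F$ is immediate,
$L^\times/(1+\mathfrak m_L)=F^\times/(1+\mathfrak m_v)$, and the $z_j$ extend to
$L^\times$. We check that the extensions satisfy \eqref{eq:Cpair}. Let
$x\in L\setminus\{0,1\}$. After exchanging $x$ and $1-x$ if necessary, we may
assume $v(1-x)\le v(x)$. Choose $x'\in F$ with $v(x-x')>v(x)$. Then $x'$ and
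$1-x'$ agree with $x$ and $1-x$ modulo $1+\mathfrak m_L$, so \eqref{eq:Cpair}
holds for $x$. By the norm residue theorem for $L$, the form $\Phi$ factors
through $H^k(G_L,\Fp)$. Hence $\alpha$ is nonzero over $L$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $F=\Q_p(\mu_{p^2})$. Its maximal pro-$p$ Galois group is a Demushkin group
of rank at least four with invariant $p^2$. By \cite[Theorem 1.2]{PQalg}, its
cochain algebra is $A_{2p-1}$-formal. Here $H^2$ has dimension one and the cup
product is a nondegenerate form. If two linearly independent forms commuted,
their determinant would be a nonzero multiple of this form, and the cup product
would have rank two. So the conclusion of Theorem \ref{thm:face}(ii) fails for
$F$. Its proof only uses factorisations through exterior face rings, so the
conclusion of Theorem \ref{thm:intro-main}(i) fails as well. Thus the order
$4p-2$ cannot be replaced by any order smaller than $2p$.
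\end{remark}

We now turn to approximation. The argument only needs Proposition
\ref{prop:derivation} and the identity $a^p=a$ for functions with values in
$\Fp$.

\begin{theorem}\label{thm:approx}
Let $F$ and $S$ be as in Theorem \ref{thm:intro-approx}, and assume that
$\Cb(G_F,\Fp)$ is $A_{p+1}$-formal. Then $V\to\bigoplus_{v\in S}\Fp$ is
surjective.
\end{theorem}

\begin{proof}
Let $v\in S$, with residue field $\kappa$. We also write $v$ for the induced
linear form on $V$. We first show that every derivation $D$ preserves
$\ker(v)$.

Let $x$ be a $v$-unit whose residue $\bar x$ is not a $p$-th power. The
polynomials $Y^p-\bar x^i(T^p-\bar x)$ for $0\le i<p$ are irreducible and
separable over $\kappa(T)$. Since $\kappa$ is Hilbertian, there is a $v$-unit
$t$ such that $y=t^p-x$ is a $v$-unit and $\bar x,\bar y$ are linearly
independent in $\kappa^\times/\kappa^{\times p}$. The Steinberg relation for
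$x/t^p$ gives $x\cup y=0$, and hence $Dx\cup y+x\cup Dy=0$. Taking the residue
at $v$ gives
\[
v(Dx)\,\bar y-v(Dy)\,\bar x=0
\qquad\text{in }\kappa^\times/\kappa^{\times p}.
\]
Thus $v(Dx)=0$. Since $\kappa^\times\ne\kappa^{\times p}$, the units $x$ of this
kind generate the group of all $v$-units. This proves the claim.

Now we regard elements of $V$ as functions on $G_F$, and consider the symmetric
multilinear form
\[
(a_1,\dots,a_p)\longmapsto v\bigl(\mu(a_1\cdots a_p)\bigr)
=v\bigl(D_{a_1\cdots a_{p-1}}(a_p)\bigr)
\]
on $V$. By Proposition \ref{prop:derivation} and the claim, it vanishes when one
argument lies in $\ker(v)$. It is therefore a multiple of
$v(a_1)\cdots v(a_p)$. Since $\mu(a^p)=\mu(a)=a$, the factor is $1$. So
\begin{equation}\label{eq:multiplicative}
v\bigl(\mu(a_1\cdots a_p)\bigr)=v(a_1)\cdots v(a_p)\qquad\text{for all }v\in S.
\end{equation}

Fix $v_0\in S$, and choose $a\in V$ with $v_0(a)=1$. By weak approximation,
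there is a class $b\in V$ with $v_0(b)=1$ and $v(b)=0$ for the finitely many
other $v\in S$ with $v(a)\ne0$. By \eqref{eq:multiplicative}, the class
$\mu(ab^{p-1})$ has value $1$ at $v_0$ and value $0$ at every other $v\in S$.
\end{proof}

\begin{corollary}\label{cor:function-fields}
Let $k$ be a field containing a primitive $p$-th root of unity, and let $F/k$ be
finitely generated of transcendence degree $d$. Assume that $d\ge2$, or that
$d=1$ and $k$ is Hilbertian. Then $\Cb(G_F,\Fp)$ is not $A_{p+1}$-formal.
\end{corollary}

\begin{proof}
Let $X$ be a normal projective model of $F/k$, and let $S$ be its set of prime
divisors. Their residue fields are Hilbertian. The cokernel of the map in
Theorem \ref{thm:approx} is $\operatorname{Cl}(X)/p$. The degree with respect to
a projective embedding is a nonzero homomorphism $\operatorname{Cl}(X)\to\Z$, so
this cokernel is nonzero.
\end{proof}

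\end{document}
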